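\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\proof}{\emph{Proof.~}}
\def\qed{{\hfill$\Box$}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bL}{\breve{L}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\dlog}{\operatorname{dlog}}

\title{Descent of affine buildings and the Hasse principle for flag varieties over $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $F$ be the function field of a curve over a $p$-adic field. We prove that a projective homogeneous variety over $F$ has a rational point as soon as it has one over the completion of $F$ at every discrete valuation. This confirms a conjecture of Colliot-Th\'el\`ene, Parimala and Suresh for all groups and all primes $p$, including $p=2$.

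The proof compares the Bruhat-Tits buildings of a group at neighbouring nondiscrete valuations, and rests on a period-index theorem in mixed characteristic.
\end{abstract}

\section{Introduction}

Bruhat-Tits theory turns the question whether a semisimple group over a valued field is isotropic into a question about fixed points in an affine building. That the building exists for every group and every complete real valuation was conjectured by Tits. After the work of Bruhat and Tits \cite{BT72,BT84} and Rousseau \cite{Rou}, the remaining cases were settled by M\"uhlherr, Struyve and Van Maldeghem \cite{MSV} and by Struyve \cite{Str2}. Their theorem allows wild ramification and nondiscrete valuations. We use both features to determine the isotropy of groups over function fields of $p$-adic curves.

Over a number field, projective homogeneous varieties satisfy the Hasse principle by a theorem of Harder. Colliot-Th\'el\`ene, Parimala and Suresh \cite[Conj.~1]{CPS} conjectured the same for the function field $F$ of a $p$-adic curve and its discrete valuations. They proved it for quadrics when $p\neq2$, using the patching method of Harbater, Hartmann and Krashen \cite{HHK09}. Further classical groups were treated by Reddy and Suresh \cite{RS}, Wu \cite{Wu}, and Parimala and Suresh \cite{PS22}. The most general result we know is due to Gille and Parimala \cite{GP}: the conjecture holds if $p$ does not divide the order of the automorphism group of the root system. All of these results restrict $p$ so that the ramification is tame, which makes it possible to put the group in a normal form on a regular model of $F$.

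We prove the conjecture with no restriction, and without looking for a normal form. As in \cite{HHKP} and \cite{Meh}, patching reduces the problem to the Henselizations of $F$ at arbitrary valuations. The difficult ones are the real valuations whose residue field is algebraic over $\mathbb{F}_p$. They have rational rank one or two.

In rational rank one we show that the only obstruction to a rational point is a Brauer class. The main step is the equality of period and index for $p$-primary classes over the strict Henselization (Theorem~\ref{thm:pi}).

In rational rank two there are further obstructions, and here the building is needed. We move the valuation slightly and show, by counting, that the building over the strict Henselization acquires no new walls. If the group is anisotropic, Frobenius fixes an isolated point lying on no wall. This configuration survives the deformation, so the group stays anisotropic.

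Finiteness of the residue field is used several times, so we say nothing about curves over other complete fields. Nor do we treat the companion conjecture of \cite{CPS} on torsors.

\section{Preliminaries}

This section fixes notation and states the results we quote. Throughout, $K$ is a finite extension of $\Q_p$ and $F$ is the function field of a curve over $K$.

\subsection{Valuations of $F$}\label{sec:val}

A \emph{model} is a regular integral scheme with function field $F$ which is flat and projective over $\cO_K$. Models exist by \cite{Lip}. A valuation of $F$ is \emph{divisorial} if it comes from a point of codimension one on some model. We call a real valuation $v$ of $F$ \emph{residually algebraic} if its ring contains $\cO_K$ and its residue field is algebraic over $\mathbb{F}_p$.

For such a $v$ we write $L$ for the Henselization of $F$, $\bL$ for the strict Henselization, $\cO$ for the valuation ring of $\bL$, and $\Gamma$ for the value group. The group $\Gamma$ has rational rank one or two. Finite extensions of $L$ and $\bL$ are fields of the same kind, attached to finite extensions of $F$. The maximal unramified extension of $K$ is a $C_1$ field \cite{Lan}. Hence $\bL$ has cohomological dimension at most $2$ and is a $C_2$ field: an anisotropic form of degree $N$ over $\bL$ has at most $N^2$ variables.

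The union of an infinite sequence of quadratic transforms of a two-dimensional regular local ring is a valuation ring, and the ring of $v$ arises in this way from its centre on a model \cite{Abh}. Taking strict Henselizations, we get $\cO=\bigcup R_n$, where $R_n$ is regular local with residue field $\Fp$. One can choose parameters $s_n,t_n$ of $R_n$ such that, up to interchanging $s_n$ and $t_n$,
\begin{equation}\label{eq:quad}
s_n=s_{n+1},\qquad t_n=s_{n+1}(t_{n+1}+c_n),
\end{equation}
where $c_n$ is a Teichm\"uller representative. By embedded resolution of curves, finitely many elements of $\bL^\times$ can always be written as units of some $R_n$ times Laurent monomials in a suitable system of parameters.

A smooth variety over a Henselian real valued field has a rational point if it has one over the completion. We use this without further mention.

\subsection{Flag varieties and patching}

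A projective homogeneous variety under a connected linear algebraic group is a variety of parabolic subgroups of a semisimple group. We call it a \emph{flag variety}. For a point $P$ of the closed fibre of a model, $F_P$ denotes the fraction field of the completed local ring at $P$. The following theorem carries no hypothesis on $p$.

\begin{theorem}[\cite{GP}]\label{thm:patch}
Let $X$ be a flag variety over $F$. If $X(F_P)\ne\emptyset$ for all points $P$ of the closed fibre of some model, then $X(F)\neq\emptyset$.
\end{theorem}

\begin{lemma}[\cite{HHK15}, Prop.~5.8]\label{lem:spread}
If an $F$-variety has an $F_\eta$-point, where $\eta$ is the generic point of a component of the closed fibre, then it has an $F_P$-point for all but finitely many points $P$ of that component.
\end{lemma}

\subsection{Fields of cohomological dimension two}

Let $X$ be a flag variety over a field $E$ of characteristic zero. Its geometric Picard group is the permutation lattice of an \'etale $E$-algebra $E'$. The elementary obstruction to a rational point is therefore a class $\beta(X)\in\Br(E')$. It is compatible with field extensions and vanishes if $X(E)\ne\emptyset$.

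Call $E$ \emph{good} if $\operatorname{cd}E\le2$ and if, over every finite extension, period and index agree for all Brauer classes and all torsors under simply connected semisimple groups are trivial.

\begin{theorem}[\cite{BCS}, \S3]\label{thm:bcs}
Over a good field, $\beta(X)=0$ implies $X(E)\neq\emptyset$.
\end{theorem}

\begin{theorem}\label{thm:serre}
Let $E$ have characteristic zero and $\operatorname{cd}E\le2$.
\begin{itemize}
\item[(a)] If period and index agree over all finite extensions, then $H^1(E,G)=1$ for $G$ simply connected semisimple without factors of type $\mathsf{E}_8$ \cite[Thm.~1.2]{CGP}.
\item[(b)] A torsor under the split group $\mathsf{E}_8$ which is trivial over a cyclic extension of degree $2$, $3$ or $5$ is trivial \cite[\S IV.2]{Gil}.
\item[(c)] If $\operatorname{cd}_\ell E\le1$ for $\ell=2,3,5$, then $H^1(E,\mathsf{E}_8)=1$ \cite[\S4.4]{Ser}.
\item[(d)] The reduced norm of every central simple $E$-algebra is surjective \cite{Sus}.
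\end{itemize}
\end{theorem}

\begin{theorem}[de Jong and Starr \cite{dJS}]\label{thm:djs}
Period and index agree over the function field of a surface over an algebraically closed field of any characteristic.
\end{theorem}

\subsection{Bruhat-Tits buildings}\label{sec:bt}

Let $G$ be a semisimple group over a field $E$ with a Henselian real valuation $v$. Let $S$ be a maximal split torus, with centralizer $Z$ and normalizer $N$. For a nondivisible root $a$ let $U_a\supset U_{2a}$ be the root group. For $1\ne u\in U_a(E)$ let $m(u)$ be the unique element of $N(E)\cap U_{-a}(E)\,u\,U_{-a}(E)$.

The group $N(E)$ acts affinely on $A=X_*(S)\otimes\R$. An element $z\in Z(E)$ acts by the translation $\nu(z)$ with $\langle\chi,\nu(z)\rangle=-v(\chi(z))$ for all $E$-characters $\chi$ of $Z$. The element $m(u)$ acts as the reflection in a hyperplane $a+\varphi_a(u)=0$. These hyperplanes are the \emph{walls}. We fix the origin by choosing a nontrivial element $u_a\in U_a(E)$ for each simple root and requiring $\varphi_a(u_a)=0$.

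\begin{theorem}[\cite{BT72,BT84,MSV,Str2}]\label{thm:exist}
The functions $\varphi_a$ form a valuation of the root datum of $G(E)$. In particular $\varphi_a(uu')\ge\min(\varphi_a(u),\varphi_a(u'))$, with equality if the two values differ.
\end{theorem}

The theorem is stated in these sources for complete fields. It holds for $E$ by restriction, because completion does not change the rank of $G$. We obtain an $\R$-building $\cB\supset A$, on which $G(E)$ and all semilinear automorphisms preserving $v$ act. For $o\in A$ let $H_o$ be the group generated by all $u\in U_a(E)$ with $a(o)+\varphi_a(u)\ge0$. We need four facts.
\begin{itemize}
\item[(B1)] An element $u\in U_a(E)$ fixes the half-apartment $a+\varphi_a(u)\ge0$.
\item[(B2)] Any two points lie in an apartment, and $H_o$ is transitive on the apartments containing $o$ \cite[\S7.4]{BT72}.
\item[(B3)] Point stabilizers are bounded subgroups of $G(E)$. This follows from Rousseau's embedding of $\cB$ in the completed building over a splitting field, see \cite{Rou} and \cite[\S2.7]{MSV}.
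\item[(B4)] A finitely generated group of automorphisms of $\cB$ with a bounded orbit fixes a point, even if $\cB$ is not complete \cite{Str1}.
\end{itemize}

\subsection{Ultraproducts}

Ultraproducts are taken over a fixed nonprincipal ultrafilter on $\mathbb{N}$, and `almost all $n$' refers to it. We use {\L}o\'s's theorem, and \emph{saturation}: countably many first-order conditions can be satisfied simultaneously if any finitely many of them can.

\section{Statement of the main result}

\textbf{Main Result.} \emph{Let $p$ be any prime and let $F$ be the function field of a curve over a finite extension of $\Q_p$. Let $X$ be a projective homogeneous variety under a connected linear algebraic group over $F$. If $X$ has a point over the completion $F_v$ for every divisorial valuation $v$, then $X(F)\neq\emptyset$.}

Divisorial valuations are discrete, so this implies Conjecture~1 of \cite{CPS}. Some consequences are listed in Section~\ref{sec:appl}.

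\section{Period and index over the strict Henselization}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:pi}
For every residually algebraic valuation, period and index agree over $\bL$.
\end{theorem}

Our class of fields is closed under finite extensions. So it suffices to treat classes of prime period $\ell$, and we may assume $\mu_\ell\subset\bL$. By the Merkurjev-Suslin theorem such a class is a sum of symbols. If $\ell\ne p$, then $\bL^\times/\ell=\Gamma/\ell$ has dimension at most two and the class is a single symbol. If $\Gamma$ is discrete, then $\Br(\bL)=0$.

So let $\ell=p$, let $\Gamma$ be dense in $\R$, and normalize $v(p)=1$. We write $k_2=K_2/p$ and identify it with the $p$-torsion of the Brauer group.

\subsection{Three lemmas}

The first lemma is a filtered variant of a computation of Parimala and Suresh \cite{PS14}.

\begin{lemma}\label{lem:two}
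Let $\tau\in\bL^\times$ with $v(\tau)>0$. In $k_2(\bL)$, every sum of symbols $\{1+\tau a,b\}$ with $a\in\cO$ and $b\in\bL^\times$ is a sum of two such symbols.
\end{lemma}
\proof
Choose $R=R_n$ containing the given elements $a$ and one of $\tau/p$, $p/\tau$, together with parameters $s,t$ for which $\tau$, $p$ and the given elements $b$ are units times Laurent monomials. We may suppose that $\tau$ is a monomial. Let $\delta$ be the monomial generating the ideal $(\tau,p)$ of $R$. Put
\[
\Sigma=\{1+\tau R,s\}+\{1+\tau R,t\},
\]
and let $\Psi_j$ be the group generated by $\{1+\tau\delta^jR,R^\times\}$. Our sum lies in $\Sigma+\Psi_0$, and $\Psi_j=0$ for large $j$ by Hensel's lemma. It remains to show that $\Psi_j\subset\Sigma+\Psi_{j+1}$.

Put $\rho=\tau\delta^j$ and compute modulo $\Sigma+\Psi_{j+1}$. For $x\in R^\times$ the map $y\mapsto\{1-\rho y,x\}$ is additive on $R$ and kills $pR$. Every element of $R$ is a sum of units, so it suffices to consider $\{1-\rho xb,b\}$ with $x,b\in R^\times$. By the Steinberg relation this is congruent to $-\{1-\rho xb,x\}$.

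The ring $R/p$ is finite over its subring of $p$th powers, so by Nakayama's lemma it is spanned over that subring by monomials in $s,t$. Thus $b$ is congruent modulo $p$ to a sum of terms $c^p\mu$, with $c$ a unit and $\mu$ a monomial. Finally,
\[
\{1-\rho xc^p\mu,\,x\}=-\{1-\rho xc^p\mu,\,\rho\mu\}\in\Sigma .
\]
\qed

Let $M$ be an ultraproduct of fields $\bL$ as above. Let $w$ be the coarsening of its valuation obtained by dividing out the infinitesimal values, and let $k$ be the residue field of $w$. The valuation $w$ is Henselian. Its value group is divisible and has $\R$ as its smallest nonzero convex subgroup. A finite extension of $M$ is again an ultraproduct of this kind. Similar coarsenings are used by Jahnke and Kartas \cite{JK} to pass from mixed to equal characteristic.

\begin{lemma}\label{lem:res}
The field $k$ has characteristic $p$ and satisfies $[k:k^p]\le p^2$. Period and index agree over $k$.
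\end{lemma}
\proof
Consider one factor $\bL$. Read over $\Fp$, the formulas \eqref{eq:quad} define an infinite sequence of quadratic transforms of the local ring of the affine plane at the origin. These rings map compatibly to the $\Fp$-algebra $\cO/p$. Let $V$ be the Henselization of their union. It is a valuation ring, and we get a homomorphism $V\to\cO/p$. This map is onto, because $R_n$ is spanned, modulo any power of its maximal ideal, by monomials in $s_n,t_n$ with Teichm\"uller coefficients.

The fraction field of $V$ is separably algebraic over a rational function field in two variables over $\Fp$. So it has degree $p^2$ over its $p$th powers, and period and index agree over it by Theorem~\ref{thm:djs}. Both properties pass to the ultraproduct of these fields.

Now $k$ is the residue field at a prime ideal of the ultraproduct of the rings $\cO/p$, hence also of the ultraproduct of the rings $V$. So $k$ is the residue field of a Henselian valuation on a field with the two properties. It inherits them, since $p$-independent elements lift to $p$-independent elements, and a central division algebra lifts to one of the same degree and period.
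\qed

We write $C$ for the Cartier operator.

\begin{lemma}\label{lem:darboux}
Let $[k:k^p]=p^2$ and $0\ne\omega\in\Omega^2_k$. After a finite extension of degree prime to $p$, we have $\omega=da\wedge\dlog b$ if $\omega$ is exact, and $\omega=\dlog a\wedge\dlog b$ if $C\omega=\omega$.
\end{lemma}
\proof
Choose $c\notin k^p$ and define a derivation $D$ by $dc\wedge df=D(f)\omega$. Its kernel is $k_1=k^p(c)$, and $[k:k_1]=p$. Hence $D^p=\lambda D$ for some $\lambda\in k$, and $\lambda\in k_1$ because $D$ commutes with $D^p$.

If $\lambda=0$, then $D$ is nilpotent and $k_1$-linear, so $Db=1$ for some $b$. Then $\omega=d(cb)\wedge\dlog b$, and we are in the exact case.

If $\lambda\ne0$, adjoin a $(p-1)$st root of $\lambda$. Then $D$ is diagonalizable over $k_1$, so $Db=\mu b$ with $b\ne0$ and $0\neq\mu\in k_1$. Thus $\omega=\theta\wedge\dlog b$ with $\theta=\mu^{-1}dc$. Expanding $\mu^{-1}$ in powers of $c$ gives $\theta=da+\theta_0^p\dlog c$, so that $C\omega=\theta_0\dlog c\wedge\dlog b$. If $\omega$ is exact, then $\theta_0=0$. If $C\omega=\omega$, then $\theta=\theta_0\dlog c=C\theta$, and $\theta$ is logarithmic by Cartier's theorem.
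\qed

\subsection{The filtration of $k_2(M)$}

For real $m>0$ let $\Phi^m\subset k_2(M)$ be generated by the symbols $\{1+a,b\}$ with $w(a)\ge m$. For $m\geq 0$ put $\Phi^{m+}=\bigcup_{r>m}\Phi^r$. With $e=p/(p-1)$ we have $\Phi^{e+}=0$.

By Lemma~\ref{lem:two} and {\L}o\'s's theorem, each element of $\Phi^m$ is a sum of two generators. Equality of Brauer classes is a first-order condition. So membership in $\Phi^m$ is expressed by countably many first-order conditions on four unknowns, and saturation applies to it.

For $w(x),w(y)>0$ the Steinberg relation gives
\[
\{1-x,1-y\}=-\Big\{1+\frac{xy}{1-x},\,x(1-y)\Big\}.
\]
Hence, if $r=w(x)+w(y)$ is real,
\begin{equation}\label{eq:prod}
\{1-x,1-y\}\in\Phi^{r},\qquad \{1-x,1-y\}\equiv-\{1+xy,x\}\pmod{\Phi^{r+}} .
\end{equation}

Every element of $M^\times$ is a $w$-unit times a $p$th power. Lifting symbols therefore defines a surjection $k_2(k)\to k_2(M)/\Phi^{0+}$. If $m>0$ and $\tau$ is a $p$th power with $w(\tau)=m$, there is a surjection
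\begin{equation}\label{eq:rho}
\Omega^1_k\to\Phi^m/\Phi^{m+},\qquad \bar a\dlog\bar b\mapsto\{1+\tau a,b\}.
\end{equation}
This is the map of Bloch and Kato \cite[\S4]{BK}. Its construction uses only \eqref{eq:prod} and the Steinberg relation, and not the discreteness of the valuation. The Steinberg relation also shows that it kills exact forms. For $m<e$ it kills the forms $\bar a^p\dlog\bar b$, because $1+\tau a^p$ and $(1+\tau^{1/p}a)^p$ differ by an element of value greater than $m$. So for $m<e$ it kills all closed forms.

\subsection{Proof of Theorem~\ref{thm:pi}}

Let $M$ be the ultrapower of $\bL$ and let $\alpha\in k_2(M)$. It suffices to show that the index of $\alpha$ divides $p$. Let $m$ be the supremum of the numbers $r\le e$ with $\alpha\in\Phi^r$, and put $m=0$ if there are none. If $m>0$, then $\alpha\in\Phi^m$ by saturation.

If $m=e$, then $\alpha$ is a sum of cyclic algebras which are unramified for $w$. So it is the lift of a class in $\Br(k)$ killed by $p$, and Lemma~\ref{lem:res} applies.

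Suppose $m<e$. We claim that, after an extension of $M$ of degree prime to $p$, there are $w$-units $a,b$ with $d\bar a\wedge d\bar b\neq0$ and a real $\delta>0$ such that
\[
\alpha-\{f,b\}\in\Phi^{m+\delta},\qquad
f=\begin{cases}1+\tau a&\text{if }m>0,\\ a&\text{if }m=0.\end{cases}
\]
For $m>0$, the class $\alpha$ is the image under \eqref{eq:rho} of a form $\eta$ which is not closed. Lemma~\ref{lem:darboux} gives $d\eta=d\bar a\wedge\dlog\bar b$, so $\eta-\bar a\dlog\bar b$ is closed, and the claim follows. For $m=0$, use the second case of that lemma and the injectivity of $\dlog\colon k_2(k)\to\Omega^2_k$ \cite[\S2]{BK}.

Call a pair $(f',b')$ admissible if $w(f'/f-1)\ge m+\delta$ and $w(b'/b-1)\ge\delta$. Suppose that $\alpha$ is not a symbol. By saturation there is then a largest $r$ such that $\alpha-\{f',b'\}\in\Phi^r$ for some admissible pair, and $m+\delta\le r\le e$. Let $\tau'$ be a $p$th power of value $r$. By Lemma~\ref{lem:res}, $\dlog\bar a$ and $\dlog\bar b$ form a basis of $\Omega^1_k$. Hence
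\[
\alpha-\{f',b'\}\equiv\{1+\tau'x,b\}+\{1+\tau'y,a\}\pmod{\Phi^{r+}}
\]
with $w(x),w(y)\ge0$. Put $z=\tau'y/(\tau a)$ if $m>0$, and $z=\tau'y$ if $m=0$. Then $\{f',1-z\}\equiv\{1+\tau'y,a\}$, by \eqref{eq:prod} in the first case and by antisymmetry in the second. Moreover $\{1+\tau'x,1-z\}\in\Phi^{r+}$. So the pair
\[
\big(f'(1+\tau'x),\ b'(1-z)\big)
\]
is admissible and its symbol is congruent to $\alpha$ modulo $\Phi^{r+}$. This contradicts the choice of $r$. Hence $\alpha$ becomes a symbol over an extension of degree prime to $p$.
\qed

\section{Proof of the main result}

Let $X$ be a flag variety over $F$ with a point over every divisorial completion.

\subsection{Reduction to residually algebraic valuations}

\begin{lemma}\label{lem:reduce}
If $X(L)\ne\emptyset$ for every residually algebraic valuation, then $X(F)\neq\emptyset$.
\end{lemma}
\proof
Call a point $P$ of the closed fibre of a model bad if $X(F_P)=\emptyset$. By Lemma~\ref{lem:spread} a model has finitely many bad points, all of them closed. Blow them up and repeat. If the process stops, Theorem~\ref{thm:patch} applies.

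Otherwise K\"onig's lemma yields an infinite sequence of quadratic transforms at bad points. Their union is a valuation ring whose residue field is algebraic over $\mathbb{F}_p$. Henselization commutes with this union, so $X$ has no point over the Henselization of $F$ at this valuation. By hypothesis the valuation is not real, so it has rank two. But then it has a divisorial coarsening, and its Henselization contains the Henselization at that coarsening. This is a contradiction.
\qed

\subsection{Rational rank one}

\begin{lemma}\label{lem:good}
The field $\bL$ is always good. The field $L$ is good if $\Gamma$ has rational rank one.
\end{lemma}
\proof
The conditions on dimension and on period and index hold for $\bL$ by Section~\ref{sec:val} and Theorem~\ref{thm:pi}. We verify them for $L$ in rational rank one. Fix a prime $\ell$ and assume $\mu_\ell\subset L$. The group $\Delta=\operatorname{Gal}(\bL/L)$ is procyclic and torsion free, with generator $\sigma$. If its order is prime to $\ell$, both conditions at $\ell$ are inherited from $\bL$. So assume that $\ell^\infty$ divides its order. Since the residue fields are algebraic over $\mathbb{F}_p$, units are norms from unramified extensions.

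\emph{Dimension.} By the Hochschild-Serre spectral sequence, $H^3(L,\mu_\ell^{\otimes2})$ is the group of coinvariants of $\sigma$ on $H^2(\bL,\mu_\ell^{\otimes2})$. It is therefore generated by corestrictions, from finite unramified extensions, of classes $\chi\cup\{a,b\}$ with $\chi$ an unramified character. As $\Gamma/\ell$ is cyclic, we may take $a$ to be a unit, and then $\chi\cup a=0$. So $H^3$ vanishes. The same holds for all finite extensions, whence $\operatorname{cd}_\ell L\le2$.

\emph{Period and index.} Let $\alpha\in\Br(L)$ have period $\ell$. A class of period $\ell$ which is split by $\bL$ has the form $(\chi,b)$ with $\chi$ unramified of order $\ell$. So we may assume that $\alpha$ has index $\ell$ over $\bL$. Choose an unramified extension $L'/L$, of degree $n$ say, over which $\alpha$ is represented by a division algebra $D'$ of degree $\ell$.

The algebra $D'$ is the centralizer of $L'$ in an algebra of class $\alpha$. By the Skolem-Noether theorem it has a $\sigma$-semilinear automorphism $\theta$ with $\theta^n=\Int(c)$ and $\theta(c)=c$. Enlarging $L'$ by degree $\ell$ replaces $c$ by $c^\ell$, whose value lies in $\Gamma$. Dividing by an element of $L$, we may thus assume that $c$ is a unit. Then $c$ is the norm of an element $d$ in the unramified extension $L'(c)/L(c)$, whose Galois group is generated by $\theta$. The automorphism $\Int(d^{-1})\theta$ has order $n$, so $D'$ descends to an $L$-algebra $D$ of degree $\ell$.

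Now $\alpha=[D]+(\chi,b)$ with $\chi$ as before. By Theorem~\ref{thm:serre}(d), $b$ is the reduced norm of some $y\in D$. In a maximal subfield containing $y$, the element $b/y^\ell$ is a unit. This subfield splits both summands, so $\alpha$ has index $\ell$.

\emph{Torsors.} Let $E$ be one of the two fields, or a finite extension of it. By Theorem~\ref{thm:serre}(a) we only need $H^1(E,\mathsf{E}_8)=1$. Let $E_\infty$ be the closure of $E$ under cyclic extensions of degree $2$, $3$ and $5$. Every element of $E_\infty$ is a $30$th power, and we claim that $\operatorname{cd}_\ell E_\infty\le1$ for $\ell=2,3,5$. For $\ell\ne p$ this holds because the value group is $\ell$-divisible. For $\ell=p$ the completion of $E_\infty$ is perfectoid, so its Galois group is that of a field of characteristic $p$ \cite{Sch}. Parts (c) and (b) of Theorem~\ref{thm:serre} finish the proof.
\qed

\begin{cor}\label{cor:rankone}
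If $\Gamma$ has rational rank one, then $X(L)\neq\emptyset$.
\end{cor}
\proof
Each component of $\beta(X)$ is a Brauer class over a finite extension of $F$ which vanishes at all divisorial completions. Such a class is zero, by purity and Grothendieck's theorem that a model has trivial Brauer group (see \cite[\S4]{CPS}). Now apply Theorem~\ref{thm:bcs}.
\qed

\subsection{Moving a valuation of rational rank two}

From now on $\Gamma$ has rational rank two. On a suitable model, the local ring $R$ at the centre of $v$ has parameters $s,t$ with rationally independent values. Then $v$ is the monomial valuation with weights $v(s),v(t)$. Its residue field is the finite residue field of $R$, and we identify $\Gamma$ with $\Z^2$. Any pair of positive weights defines a monomial valuation of $R$, which is divisorial if the ratio of the weights is rational.

Take a sequence of weights with irrational ratios which converges to a given pair of positive weights. The ultraproduct of the corresponding Henselizations is Henselian, and the valuation which it induces on $F$ refines the monomial valuation with the limit weights. So it contains the Henselization at the latter.

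Applied to limits with rational ratio, this shows that the weights of irrational ratio for which $X$ has a point over the Henselization are dense. So we can choose monomial valuations $v_n$ of this kind, with Henselizations $L_n$ and weights converging to those of $v$, such that
\begin{equation}\label{eq:points}
X(L_n)\ne\emptyset\quad\text{for all }n .
\end{equation}
Applied to this sequence, the same remark embeds $L$ in the ultraproduct of the $L_n$. All these fields have the same residue field. The embedding therefore extends to an embedding of $\bL$ in the ultraproduct of the $\bL_n$ which commutes with the Frobenius $\sigma$.

Thus any finite amount of algebraic data over $\bL$ gives data over $\bL_n$ for almost all $n$, which we denote by the same letters. An element keeps its value in $\Z^2$. Only the embedding of $\Q^2=\Gamma\otimes\Q$ in $\R$ changes with $n$, and any strict inequality between two elements of $\Q^2$ remains valid for large $n$.

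\subsection{Counting walls}

\begin{lemma}\label{lem:count}
Let $f$ be an anisotropic form of degree $N$ in $d$ variables over $\bL$. Then $v\circ f$ takes at least $d$ values modulo $N\Gamma$.
\end{lemma}
\proof
There are $N^2$ classes modulo $N\Gamma$. Let $v(c_1),\dots,v(c_r)$ represent those which are missed. Then $f+\sum c_iz_i^N$ is anisotropic, since its nonzero summands have distinct values. The $C_2$ property gives $d+r\le N^2$.
\qed

\begin{lemma}\label{lem:div}
A finite-dimensional division algebra $D$ over $\bL$, commutative or not, remains a division algebra over $\bL_n$ for almost all $n$.
\end{lemma}
\proof
Extend $v$ to $D$. By Lemma~\ref{lem:count}, applied to the norm form, $D$ has a basis $(e_i)$ whose values lie in distinct classes modulo $\Gamma$. In each product $e_ie_j=\sum c_{ijk}e_k$, one term has value $v(e_i)+v(e_j)$ and the others have strictly greater value. This remains true for almost all $n$. Give $e_i$ the same value in $\Q^2$ over $\bL_n$. Then every nonzero element has a unique term of least value, and least values add under multiplication. So there are no zero divisors.
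\qed

Let $G$ be a semisimple group over $\bL$, with the notation of Section~\ref{sec:bt}.

\begin{lemma}\label{lem:rank}
For almost all $n$, the torus $S$ is maximal split over $\bL_n$.
\end{lemma}
\proof
By Lemma~\ref{lem:div}, a finite Galois extension splitting $Z$ stays a field. So the centre of $Z$ acquires no new split subtorus, and every flag variety of $Z$ over $\bL_n$ comes from one over $\bL$. Let $Y$ be such a variety, of positive dimension. It has no $\bL$-point, so $\beta(Y)\neq0$ by Lemma~\ref{lem:good} and Theorem~\ref{thm:bcs}. By Lemma~\ref{lem:div} this class stays nonzero, so $Y(\bL_n)=\emptyset$.
\qed

We can now compare the buildings $\cB$ and $\cB_n$ of $G$ over $\bL$ and $\bL_n$. Let $A$ and $A_n$ be the apartments of $S$, with origins defined by the same elements $u_a$. Both contain $A_\Q=X_*(S)\otimes\Q^2$. The group $N(\bL)$ is generated by $Z(\bL)$ and the $m(u_a)$. Its action therefore preserves $A_\Q$ and is computed there from values in $\Z^2$, without reference to their order. Consequently, for a given $u\in U_a(\bL)$, the value $\varphi_a(u)\in\Q^2$ is the same over $\bL_n$ for almost all $n$.

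\begin{lemma}\label{lem:walls}
For almost all $n$ and each nondivisible root $a$, every value of $\varphi_a$ on $U_a(\bL_n)$ is already taken on $U_a(\bL)$.
\end{lemma}
\proof
Put $d_1=\dim U_a/U_{2a}$, $d_2=\dim U_{2a}$ and $N=2(d_1+2d_2)$. We show that $\varphi_a$ takes at least $d_1+4d_2$ values modulo $\Gamma$ over $\bL$, and at most that many over $\bL_n$.

Let $f(u)$ be the determinant of the block $\operatorname{Lie}U_{-a}\to\operatorname{Lie}U_a$ of $\operatorname{Ad}(u)$. In exponential coordinates, of weights $1$ and $2$, it is a weighted homogeneous polynomial of degree $N$. Multiplying $u$ on either side by elements of $U_{-a}$ does not change this determinant. So $f(u)=f(m(u))\ne0$ for every rational $u\neq1$. Comparing two elements $m(u)$ by means of the character $\det(\operatorname{Lie}U_a)$ of $Z$ gives
\[
v(f(u))=N\varphi_a(u)+\text{constant}.
\]
In particular the weighted dilation by a scalar $c$ adds $v(c)$ to $\varphi_a$, so the set of values is a union of cosets of $\Gamma$.

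Substitute for each coordinate of weight $2$ the anisotropic form $\langle1,s,t,st\rangle$ in four new variables. This turns $f$ into an anisotropic form of degree $N$ in $d_1+4d_2$ variables, and Lemma~\ref{lem:count} gives the lower bound.

For the upper bound we apply Theorem~\ref{thm:exist} over $\bL_n$. The function $2\varphi_a$ is a valuation on the vector space $U_{2a}$, so it takes at most $d_2$ values modulo $\Gamma$ there. Hence $\varphi_a$ takes at most $4d_2$ values modulo $\Gamma$ on $U_{2a}$. Let $u_1,\dots,u_r$ represent distinct classes other than these. A nonempty product of dilates of distinct $u_i$ has its value in one of these $r$ classes, so it does not lie in $U_{2a}$. The $u_i$ are thus linearly independent in $U_a/U_{2a}$, and $r\le d_1$.

Finally, choose $d_1+4d_2$ elements of $U_a(\bL)$ with values in distinct classes. They keep their values over $\bL_n$, and so represent all classes there.
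\qed

\subsection{Descent along the Frobenius}

Now let $G$ be a semisimple group over $L$, and let $\cB$ be its building over $\bL$. Every point of $\cB$ is fixed by a power of $\sigma$, so $\sigma$ fixes a point $o$ by (B4). Choose $S$ with $o\in A$. By (B2) there is a $g\in H_o$ such that $\sigma'=g^{-1}\sigma$ stabilizes $A$. It follows that $\sigma(H_o)=gH_og^{-1}=H_o$.

The next lemma is a form of unramified descent, compare \cite[\S5]{BT84} and \cite{Rou}. We include a proof because the valuation is not discrete and $G$ need not be quasi-split over $\bL$.

\begin{lemma}\label{lem:lang}
If $G$ is anisotropic over $L$, then $o$ lies on no wall of $A$, and it is the only point of $A$ fixed by $\sigma'$.
\end{lemma}
\proof
The roots of the walls through $o$ form a $\sigma'$-stable root system, whose Weyl group is realized in $H_o$. If this system is not empty, we can change $g$ so that $\sigma'$ preserves a set of positive roots, and hence the sum of their coroots. So if either assertion fails, there are a nontrivial cocharacter $\lambda$ of $S$ and a $g\in H_o$ with $\sigma(\lambda)=g\lambda g^{-1}$. Let $P$ be the proper parabolic subgroup defined by $\lambda$. We conjugate $P$ to a $\sigma$-invariant subgroup.

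Fix a faithful representation $V$ of $G$ over $L$. By (B3) there is a norm on $V\otimes\bL$ which is invariant under $\sigma$ and under the stabilizer of $o$. Write $\cA_c$ and $\cA_{<c}$ for the sets of endomorphisms of operator norm at most $c$ and less than $c$. If a cocharacter maps $\cO^\times$ to isometries, then its weight projectors lie in $\cA_1$, because the residue field is infinite.

The quotient $\cA_1/\cA_{<1}$ is a finite-dimensional $\Fp$-algebra on which $\sigma$ acts as a Frobenius. Conjugating a generator $u\in U_a(\bL)$ of $H_o$ by $a^\vee(\cO^\times)$ shows that its reduction is joined to $1$ by a polynomial curve inside the reduction of $H_o$. That reduction is thus a closed connected $\sigma$-stable subgroup. By Lang's theorem there is an $h\in H_o$ with $\sigma(h)gh^{-1}\in1+\cA_{<1}$. After conjugating $\lambda$ and $P$ by $h$ we have
\begin{equation}\label{eq:close}
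\sigma(P)=gPg^{-1}\quad\text{for some }g\in G(\bL)\cap(1+\cA_c),\quad c<1 .
\end{equation}

The weight projectors of $\lambda$ lie in $\cA_1$. Block triangular decomposition therefore gives $g=uq$ with $q\in P$ and with $u\in1+\cA_c$ in the opposite unipotent radical. Both factors lie in $G$ by \cite[Prop.~2.1.8]{CGPr}. So we may take $g=u$.

Put $c'=c\max(c,|p|)$. The map $x\mapsto x-1$ is a homomorphism from $G(\bL)\cap(1+\cA_c)$ to the $\Fp$-vector space $\cA_c/\cA_{c'}$. Its image contains a polynomial curve through $0$ and $u-1$, obtained by conjugating $u$ with the values of $\lambda$ at Teichm\"uller representatives. This curve and its finitely many $\sigma$-conjugates generate a closed connected $\sigma$-stable subgroup of a finite-dimensional subspace. Lang's theorem gives an $h\in G(\bL)\cap(1+\cA_c)$ with $\sigma(h)uh^{-1}\in1+\cA_{c'}$. Conjugating by $h$, we obtain \eqref{eq:close} with $c'$ in place of $c$.

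The iteration converges to a $\sigma$-invariant proper parabolic subgroup over the completion of $\bL$. The fixed field of $\sigma$ there is the completion of $L$ \cite{Ax}. So $G$ is isotropic over $L$, a contradiction.
\qed

\begin{theorem}\label{thm:open}
If $G$ is anisotropic over $L$, then it is anisotropic over $L_n$ for almost all $n$.
\end{theorem}
\proof
The action of $\sigma'$ on $A$ is determined by its action on $X_*(S)$ and by the walls of the elements $g^{-1}\sigma(u_a)g$. So it preserves $A_\Q$, and acts on $A_\Q$ in the same way over $\bL_n$ for almost all $n$. By Lemma~\ref{lem:lang} its linear part fixes no nonzero vector. Hence $o\in A_\Q$, and $o$ is the only fixed point of $\sigma'$ in $A_n$.

As $o$ lies on no wall of $A$, the element $g$ is a product of root elements $u$ with $a(o)+\varphi_a(u)>0$. These inequalities persist. So by (B1), $g$ fixes a neighbourhood of $o$ in $A_n$, and $\sigma=g\sigma'$ fixes $o$ in $\cB_n$.

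By Lemma~\ref{lem:walls}, $o$ lies on no wall of $A_n$ either. So each element of the group $H_o$ formed over $\bL_n$ fixes a neighbourhood of $o$ in $A_n$. By (B2), every segment of $\cB_n$ issuing from $o$ then begins inside $A_n$. If $\sigma$ fixed a second point, it would fix such a segment, and $\sigma'$ would fix an initial part of it. This is impossible.

So $o$ is the only fixed point of $\sigma$ in $\cB_n$, and it is fixed by $G(L_n)$. By (B3) this group is bounded, so $G$ contains no nontrivial split torus over $L_n$.
\qed

\subsection{End of the proof}

Write $X$ as a variety of parabolic subgroups of a semisimple $F$-group, and let $P$ be a minimal parabolic subgroup of this group over $L$. Theorem~\ref{thm:open}, applied to the derived group of a Levi factor of $P$, shows that $P$ remains minimal over $L_n$ for almost all $n$. By \eqref{eq:points}, some parabolic subgroup in the conjugacy class $X$ contains $P$. Such a subgroup is unique, hence defined over $L$.

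So $X(L)\neq\emptyset$ in rational rank two. Together with Corollary~\ref{cor:rankone} and Lemma~\ref{lem:reduce}, this proves the main result.
\qed

\section{Consequences for forms, algebras and Tits diagrams}\label{sec:appl}

In the following statements $p$ is arbitrary and $v$ runs through the divisorial valuations of $F$.

\begin{cor}
\begin{itemize}
\item[(a)] A nondegenerate quadratic form of dimension at least three over $F$ is isotropic if it is isotropic over every $F_v$.
\item[(b)] The index of a central simple $F$-algebra is the least common multiple of its indices over the fields $F_v$.
\item[(c)] In the Tits diagram of a semisimple $F$-group, a Galois orbit of nodes is encircled if and only if all of its nodes are encircled over every $F_v$. In particular, a group which is quasi-split over every $F_v$ is quasi-split over $F$.
\end{itemize}
\end{cor}
\proof
Apply the main result to the quadric, to the generalized Severi-Brauer varieties, and to the flag variety of the given orbit.
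\qed

Part (a) removes the restriction $p\ne2$ from \cite{CPS}, and part (b) removes the restriction in \cite{RS} that the period be prime to $p$. Part (c) includes all forms of the exceptional groups at the primes $2$, $3$, $5$ and $7$.

\end{document}
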